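# Anderson Localization for All Time for the Nonlinear Random Schrödinger Equation on $\mathbb Z^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every dimension Anderson localization survives a weak cubic nonlinearity $\beta|u|^2u$ for all time. The linear operator is assumed to be completely localized. The initial state is Gaussian, with an envelope that need only decay like a large power of $|x|$. With probability $1-O(|\beta|^c)$ the solution is almost periodic and keeps the same envelope. For every $\beta$ and almost every potential, the initial states that stay localized forever have positive measure.

## I. Introduction

The linear theory of Anderson localization [An] concerns the operator
$$H_0=\Delta+\gamma V\quad\text{on }\ell^2(\mathbb Z^d).\tag{1.1}$$
Here $(\Delta u)(x)=\sum_{|y-x|=1}u(y)$, $|\cdot|$ is the $\ell^1$ norm, $\gamma>0$, and $V$ is multiplication by i.i.d. random variables $v_x$. For large $\gamma$ the spectrum is almost surely pure point [FS, AM], and wave packets do not spread [Ai].

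A mean field interaction leads to the equation
$$i\partial_tu=(\Delta+\gamma V)u+\beta|u|^2u,\qquad u(0)=u_0,\tag{1.2}$$
which is globally well posed in $\ell^2$. The basic question is whether its solutions stay localized for all time; see the survey [FKS2]. With this question in view, Soffer and Wang [SW] replaced $\beta|u|^2$ by a given time periodic potential that decays exponentially in space, and proved localization at large disorder. Bourgain and Wang [BW1] did the same for quasi-periodic potentials.

For (1.2) itself, two kinds of results are available. The first concerns special solutions. Localized quasi-periodic solutions were constructed at large disorder in [BW2], and at any disorder for $d=1$ in [LW]. They lie on finite dimensional tori. Infinite dimensional tori were found in [FSW, Pö], for related models without linear hopping and with superexponential decay. The second kind concerns general data but finite times [WZ, CSZ, CSW]. For example, for $d=1$ and hopping and nonlinearity of size $\epsilon$, the second moment stays bounded up to time $\exp(c\log^2\epsilon/\log|\log\epsilon|)$ [MSWZ]. Simulations at moderate $\beta$ show subdiffusive spreading [PS, FlKS]. On the other hand, Johansson, Kopidakis and Aubry [JKA] conjectured, for $d=1$, that a small initial state lies on an infinite dimensional KAM torus with probability close to one.

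We prove a version of this conjecture in every dimension. Our assumptions are the following.

**(H1)** The $v_x$ have a density $g$ of bounded variation, supported in $[-1,1]$.

**(H2)** Almost surely $H_0$ has an orthonormal basis of real eigenfunctions $\phi_j$, and for some $C_0,\mu>0$
$$\mathbb E\,Q(x,y)\le C_0e^{-\mu|x-y|},\qquad Q(x,y):=\sum_j|\phi_j(x)\phi_j(y)|.$$

**(H3)** $u_0(x)=\psi(x)+\sigma_x\xi_x$, where the $\xi_x$ are independent standard complex Gaussians, independent of $V$. The deterministic sequences $\psi,\sigma$ satisfy, for some $C_1$,
$$0<\sigma_x\le(2+|x|)^{-\alpha},\qquad|\psi(x)|\le C_1\sigma_x,\qquad|\log\sigma_x-\log\sigma_y|\le C_1+\tfrac{\mu}{100}|x-y|.$$

*Remark.* (H1) allows the uniform distribution. (H3) allows power law, stretched exponential and exponential envelopes. The assumption (H2) holds in the following well known cases; see [Ai, KS, Si] and [AW].

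**Localization Theorem.** *Assume (H1). For every $d$ and $\mu$ there are $\gamma_0,C_0$ such that (H2) holds for all $\gamma\ge\gamma_0$. If $d=1$, then for every $\gamma>0$ it holds with some $\mu,C_0$.*

The main result is

**Theorem 1.1.** *There are $\alpha,c>0$, depending only on $d$, with the following property. Assume (H1–3) and let $\beta\ne0$. Then there is an event $\mathcal G$ with*
$$\mathbb P(\mathcal G)\ge1-C|\beta/\gamma|^c$$
*such that:*

- *on $\mathcal G$, the solution $t\mapsto u(t)\in\ell^2(\mathbb Z^d)$ of (1.2) is almost periodic;*
- *for every $x\in\mathbb Z^d$,*
$$\mathbb E\Big[\mathbf 1_{\mathcal G}\,\sup_{t\in\mathbb R}|u(t,x)|^2\Big]\le C\sigma_x^2.\tag{1.3}$$

*The constant $C$ depends only on $d,g,\mu,C_0,C_1$ and a positive lower bound for $\gamma$.*

Thus, on $\mathcal G$, every moment that is finite in mean at $t=0$ stays bounded for all time. The theorem covers small $\beta$ at fixed disorder, and also any fixed $\beta$ at large disorder. Without any smallness we obtain

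**Corollary 1.2.** *Assume (H1–3) and let $\beta\ne0$ be arbitrary. For almost every $V$ there is a set of initial states of positive Gaussian measure for which $u$ is almost periodic and*
$$\sum_x(2+|x|)^{-d-1}\sigma_x^{-2}\sup_{t\in\mathbb R}|u(t,x)|^2<\infty.\tag{1.4}$$

*Remark.* The Gaussian part of $u_0$ may be small compared with $\psi$, which affects only $C_1$. The proof does not allow us to remove it, so a single deterministic state such as $\delta_0$ is not covered. Our $\alpha$ is very large, whereas [JKA] suggests that square summability should suffice. Nothing is claimed outside $\mathcal G$.

The proof constructs a torus with one angle for each eigenfunction. It has three ingredients.

(i) *Sums of eigenvalues.* We bound integer combinations of boundedly many eigenvalues from below, in any dimension. For $d=1$, related estimates appear in [FKS1, LW, DHP].

(ii) *A diagonal twist.* We know of no usable bound on the inverse of the twist matrix of (1.2). However, this matrix is a diagonal matrix plus a term generated by the Hartree potential. The Hartree potential can be subtracted from $V$ at a small cost in total variation. This combines Wick ordering with the sprinkling argument of percolation theory.

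(iii) *An iteration with fractional moments.* With power law decay there are too many small denominators for the usual Diophantine conditions. We measure Fourier coefficients in $\ell^s$, $s\ll1$, and show that on average only a small part of this norm is resonant. The use of fractional powers is inspired by [AM]. The algebra of the Newton step is that of [Mo, LGJV]. For full dimensional tori of NLS on the circle, and the role of the decay rate there, see [Bo, BCGP, BP, TL].

We prove (i) in sect. II, (ii) in sect. III and (iii) in sect. IV. Sect. V completes the proofs.

## II. Sums of eigenvalues

Put $J=1/\gamma$ and $H=J\Delta+V$, with $H\phi_j=E_j\phi_j$. Rescaling $u$ and $t$ turns (1.2) into
$$i\partial_tu=Hu+\beta|u|^2u,\qquad\beta=\pm1,\qquad u_0=\psi+e^{-\lambda}\xi.\tag{2.1}$$
Here $\lambda(x)=\lambda_*-\log\sigma_x$, and $\lambda_*=\frac12\log|\gamma/\beta|$ in terms of the original parameters. With $A=\alpha-1$, we use only that
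$$\lambda(x)\ge\max\big(\lambda_*,A\log(2+|x|)\big),\quad|\lambda(x)-\lambda(y)|\le C_1+\tfrac\mu{100}|x-y|,\quad|\psi|\le C_1e^{-\lambda}.\tag{2.2}$$
We prove Theorem 1.1 for (2.1) under (2.2), with $\sigma=e^{-\lambda}$ and $\mathbb P(\mathcal G)\ge1-Ce^{-c\lambda_*}$.

Fix
$$\kappa=10^{-7},\qquad s=10^{-5},\qquad B=10^{10}.$$
The number $A$ is large, depending only on $d$. We may assume that $\lambda_*$ is large in terms of all other constants, since otherwise we can take $\mathcal G=\emptyset$. In particular $\sum_xe^{-\kappa\lambda(x)}\le1$. The letter $k$ denotes a finitely supported integer vector, and $|k|=\sum|k_j|$. Exponents written $O(1)$ depend only on $d$.

**Proposition 2.1.** *With probability at least $1-Ce^{-\lambda_*/A}$ there are points $x_j$ such that, with $\lambda_j=\lambda(x_j)$,*
$$\sum_x|\phi_j(x)|e^{20|\lambda(x)-\lambda_j|}\le e^{\kappa\lambda_j},\qquad\sum_je^{-\kappa\lambda_j}\le1,\tag{2.3}$$
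$$|k\cdot E|\ge\exp\Big(-\frac1{4B}\max_{k_j\ne0}\lambda_j\Big)\quad\text{for }0<|k|\le2B.\tag{2.4}$$

We call such $V$ *good*. To prove (2.4) we work first in finite volume. Let $m=2B$, let $L$ be a large integer, and put
$$\Lambda=[-2L,2L]^d\cap\mathbb Z^d,\qquad K=L^{dm+2d+3}.$$
Let $e_l$ be the ordered eigenvalues of the restriction $H_\Lambda$, and $\varphi_l$ its real normalized eigenvectors. Write $x^{(1)}$ for the first coordinate of $x$. Call $k$ *$\tau$-admissible* if $0<|k|\le m$ and $|\varphi_l|\le\tau$ on the face $x^{(1)}=2L$ whenever $k_l\ne0$.

The idea is to perturb $V$ near a site where the relevant eigenfunctions are small, but not all too small. The response of $k\cdot e$ is then almost a rational function of bounded degree, and its poles cannot cancel.

**Lemma 2.2.** *Suppose that $J\ge1/K$, that the $e_l$ are $1/K$-separated, and that $k$ is $\tau$-admissible with $0<\tau\le K^{-7}$. Then there is $y\in\Lambda$ with the following property. Let $\mathcal N$ be the set of neighbors of $y$ in $\Lambda$, and $P=t_1\mathbf 1_{\mathcal N}+t_2\mathbf 1_{\{y\}}$. For real $|t_1|,|t_2|\le1/(4K)$,*
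$$\Big|k\cdot e(V+P)-k\cdot e(V)-\frac{\mathcal P(t_1,t_2)}{\mathcal Q(t_1,t_2)}\Big|\le mK^9\tau^4,\qquad0<|\mathcal Q|\le C,\tag{2.5}$$
*where $\mathcal P$ is a polynomial of degree at most $(2d+1)m$ with $\max_{[-1,1]^2}|\mathcal P|\ge K^{-O(1)}\tau^2$.*

*Proof.* The indices $j,l$ range over the support of $k$.

*Choice of $y$.* We use a standard cone argument, cf. [Im]. Let
$$\Theta(r)=\max\{|\varphi_l(x)|:\ k_l\ne0,\ x\in\Lambda,\ x^{(1)}\ge r\}.$$
The eigenvalue equation at $x+(1,0,\dots,0)$ gives $\Theta(r-1)\le K^2\Theta(r)$. Also $\Theta(-2L)\ge|\Lambda|^{-1/2}>\tau\ge\Theta(2L)$. Take the least $r$ with $\Theta(r)\le\tau$, and let $(j,y)$ attain $\Theta(r)$. Then
$$|\varphi_j(y)|\ge K^{-2}\tau,\qquad|\varphi_l(y)|\le\tau,\qquad|\varphi_l|\le K^2\tau\ \text{ on }\mathcal N.\tag{2.6}$$

*The rational approximation.* Let $G_l(z)=\sum_{i\ne l}\varphi_i\varphi_i^T/(z-e_i)$, the sum being over all other eigenvalues, and let $G_l=G_l(e_l)$. The perturbed eigenvalue $z=e_l(V+P)$ satisfies $|z-e_l|\le1/(4K)$, so $\|G_l(z)P\|\le1/3$. The Schur complement formula gives
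$$z-e_l=\varphi_l^TP(1-G_l(z)P)^{-1}\varphi_l.$$
By (2.6), $|z-e_l|\le K^4\tau^2$. Since $\|G_l(z)-G_l\|\le2K^2|z-e_l|$, replacing $G_l(z)$ by $G_l$ causes an error at most $K^9\tau^4$. Write
$$\varphi_l^TP(1-G_lP)^{-1}\varphi_l=n_l/d_l,\qquad d_l=\det(1-G_lP).$$
Both $n_l$ and $d_l$ are polynomials in $(t_1,t_2)$ of degree at most $2d+1$. So (2.5) holds with $\mathcal Q=\prod d_l$ and $\mathcal P=\sum_lk_ln_l\prod_{l'\ne l}d_{l'}$.

*The lower bound.* It suffices to find a complex point of size $K^{O(1)}$ at which $|\mathcal P|\ge K^{-O(1)}\tau^2$. Take $t_1=iT$ with $T\in[K^3,2K^3]$, and put $P_0=iT\mathbf 1_{\mathcal N}$. Since $\mathbf 1_{\mathcal N}G_l\mathbf 1_{\mathcal N}$ is self-adjoint,
$$1\le|d_l(iT,0)|\le K^{O(1)},\qquad\|(1-G_lP_0)^{-1}\|\le K^5.$$
Set $\tilde\varphi_l=(1-G_lP_0)^{-1}\varphi_l$, $\chi_l=(1-G_lP_0)^{-1}G_l\delta_y$ and $\zeta_l=\chi_l(y)$. The rank one formulas read
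$$d_l(iT,t_2)=d_l(iT,0)(1-t_2\zeta_l),\qquad\frac{n_l}{d_l}(iT,t_2)=\frac{n_l}{d_l}(iT,0)+\frac{t_2\tilde\varphi_l(y)^2}{1-t_2\zeta_l}.\tag{2.7}$$

We locate the poles. We have $\chi_l=G_l(\delta_y+P_0\chi_l)$, so the Hermitian product $\langle\delta_y+P_0\chi_l,\chi_l\rangle$ is real. This says that $T\|\mathbf 1_{\mathcal N}\chi_l\|^2=\operatorname{Im}\zeta_l$. Now use $(e_l-H_\Lambda)G_l=1-\varphi_l\varphi_l^T$ and evaluate $(e_l-H_\Lambda)\chi_l$ at $y$. With (2.6) this gives
$$|(e_l-v_y)\zeta_l-1|\le C(|\zeta_l|/T)^{1/2}+K^{12}\tau^2.$$
Hence $|\zeta_l|\ge1/C$, and then $|1/\zeta_l-(e_l-v_y)|\le CK^{-3/2}$. The numbers $1/\zeta_l$ are therefore bounded and $1/(2K)$-separated.

Take $t_2=1/\zeta_j$. By (2.7), at this point
$$d_j=0,\qquad|d_l|\ge1/(CK)\ \ (l\ne j),\qquad n_j=d_j(iT,0)\tilde\varphi_j(y)^2/\zeta_j.$$
By Cramer's rule, $d_j(iT,0)\tilde\varphi_j(y)$ is a polynomial in $T$ of degree at most $2d$, equal to $\varphi_j(y)$ at $T=0$. So its modulus is at least $|\varphi_j(y)|/C$ for some $T\in[K^3,2K^3]$. For this $T$, using $|\zeta_j|\le K^6$, we get $|\mathcal P|=|k_jn_j\prod_{l\ne j}d_l|\ge K^{-O(1)}\tau^2$. $\square$

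**Lemma 2.3.** *There is $b=b(d)$ such that, with $\tau=L^{-b}$, the following holds outside an event of probability $CL^{-3}$. The $e_l$ are $1/K$-separated, and $|k\cdot e|>\tau^4$ for every $\tau$-admissible $k$.*

*Proof.* Minami's inequality [Mi] says that an interval $I$ contains two eigenvalues with probability at most $\pi^2\|g\|_\infty^2|\Lambda|^2|I|^2$. So separation fails with probability at most $C|\Lambda|^2/K\le CL^{-3}$. There are at most $CL^{dm}$ vectors $k$ with $|k|\le m$.

If $J<1/K$, the $e_l$ lie within $2d/K$ of the ordered values $v_x$. Then $|k\cdot e|\le1/K$ forces $|\sum k'_xv_x|\le C/K$ for some $0<|k'|\le m$. This has probability at most $CL^{dm}/K$.

Let $J\ge1/K$. Fix $k,y$. Let $\mathcal S$ be the set of $V$ for which the conclusion of Lemma 2.2 holds at $y$ and $|k\cdot e|\le\tau^4$. Slice $[-1,1]^\Lambda$ by planes parallel to $\mathbf 1_{\mathcal N}$ and $\mathbf 1_{\{y\}}$, and cover each slice by $CK^2$ squares of side $1/(4K)$. If a square meets $\mathcal S$, take a point of the intersection as origin. By (2.5), $|\mathcal P|\le CK^9\tau^4$ on the whole intersection.

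The Remez inequality [BG] states that, for a nonzero polynomial of degree at most $n$,
$$\operatorname{mes}\{t\in[-1,1]^2:|\mathcal P(t)|\le\delta\max_{[-1,1]^2}|\mathcal P|\}\le C_n\delta^{1/n}.$$
The at most $2d+1$ variables involved have a bounded joint density. Hence $\mathbb P(\mathcal S)\le K^{O(1)}\tau^{2/((2d+1)m)}$. Sum over $k,y$ and take $b$ large. $\square$

*Proof of Proposition 2.1.* By (H2) and Markov's inequality, outside probability $Ce^{-\lambda_*/A}$,
$$Q(x,y)\le e^{\lambda_*/A}(2+|x|)^{d+1}e^{-\mu|x-y|/2}\quad\text{for all }x,y.$$
Let $x_j$ maximize $|\phi_j|$, and put $L_j=e^{\lambda_j/A}$. Since $\phi_j(x)^2\le Q(x_j,x)$, (2.2) gives
$$|x_j|\le L_j,\qquad|\phi_j(x)|\le L_j^{d+1}e^{-\mu|x-x_j|/4}.\tag{2.8}$$
If $L_j\le L$, at least half of the mass of $\phi_j$ lies in $\Lambda$. So there are at most $CL^d$ such $j$. For $\kappa A\ge d+2$, these facts and (2.2) imply (2.3).

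Apply Lemma 2.3 for all integers $L\ge e^{\lambda_*/A}$. This excludes probability at most $Ce^{-\lambda_*/A}$. Given $0<|k|\le m$, let $L=\lceil\max_{k_j\ne0}L_j\rceil$. By (2.8), $\|(H_\Lambda-E_j)\mathbf 1_\Lambda\phi_j\|\le Ce^{-\mu L/5}$ for $k_j\ne0$. By separation, $(E_j,\pm\phi_j)$ is within $e^{-\mu L/6}$ of an eigenpair $(e_l,\varphi_l)$. Different $j$ give different $l$, by orthogonality. The relabeled vector $k$ is $\tau$-admissible, again by (2.8). Therefore
$$|k\cdot E|\ge L^{-4b}-me^{-\mu L/6}\ge\tfrac12L^{-4b}.$$
This gives (2.4) if $A\ge32bB$. $\square$

## III. The Hartree potential and the twist

Let $V$ be good. Write
$$q_j=\langle\phi_j,u_0\rangle=e^{-\lambda_j+p_j-i\vartheta_j},\qquad p_j,\vartheta_j\in\mathbb R,$$
and identify $u_0$ with $q=(q_j)$. By (2.3), $\varsigma_j:=\|e^\lambda\phi_j\|\le e^{(1+\kappa)\lambda_j}$. Decompose
$$\xi=Z_j\,e^\lambda\phi_j/\varsigma_j+\xi^{(j)},$$
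where $Z_j$ is a standard complex Gaussian independent of $\xi^{(j)}$. Given $\xi^{(j)}$, the $q_l$ with $l\ne j$ are fixed, and
$$q_j=\text{const}+Z_j/\varsigma_j.\tag{3.1}$$
Define
$$\Pi_0=\{q:\ |p_j|\le\lambda_j/100\ \text{ and }\ |Z_j|\le e^{\lambda_j}\ \text{ for all }j\}.$$
By (2.3), $\mathbb E|q_j|\le Ce^{-(1-\kappa)\lambda_j}$. By (3.1), $q_j$ has density at most $\varsigma_j^2/\pi$. Thus, for fixed good $V$,
$$\mathbb P(q\notin\Pi_0)\le C\sum_je^{-\lambda_j/200}\le Ce^{-\lambda_*/400}.\tag{3.2}$$

Let $\mathcal B(q,r)$ be the set of sequences obtained from $q$ by changing finitely many $p_j$, each by less than $r$. The $\vartheta_j$ are kept fixed. We give this ball the metric $\|p-p'\|_\infty$. For a function $a$ on a ball $\mathcal B$ put
$$|a|_{\mathcal B}=\sup_{\mathcal B}|a|+\operatorname{Lip}_{\mathcal B}a.$$
This norm is submultiplicative. All balls below are contained in $\mathcal B(q,1)$ for some $q\in\Pi_0$.

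The Hartree potential is
$$W_x=2\beta\sum_j|q_j|^2\phi_j(x)^2.$$
From $|q_j|^2\le Ce^{-1.98\lambda_j}$ and (2.3) we get
$$|W_x|_{\mathcal B}\le e^{-1.9\lambda(x)}.\tag{3.3}$$
Let $f_x$ be uniformly distributed on $[-e^{-7\lambda(x)/4},e^{-7\lambda(x)/4}]$, independent of each other and of $(V,\xi)$. Put
$$V'=V+f-W,$$
where $W$ is taken to be $0$ unless $V$ is good and $q\in\Pi_0$.

**Lemma 3.1.** *The laws of $(V',u_0)$ and $(V,u_0)$ differ by at most $Ce^{-\lambda_*/10}$ in total variation.*

*Proof.* Given $(V,u_0)$, the laws of $f-W$ and $f$ differ by at most $\sum_x|W_x|e^{7\lambda(x)/4}$. Given $(f,u_0)$, the laws of $V+f$ and $V$ differ by at most $\|g\|_{BV}\sum_x|f_x|$. Both sums are at most $Ce^{-\lambda_*/10}$. $\square$

So we may solve (2.1) with $V'$ in place of $V$, while still expanding in the eigenfunctions of $H$. From here to the end of sect. IV, a good $V$ and $f$ are fixed, $W$ is given by its formula, and $\mathbb P$ refers to $q$ alone. Write
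$$u=\sum_lc_l\phi_l,\qquad c_l=|q_l|e^{y_l-i\varphi_l}.$$
From now on $\varphi_l$ and $y_l$ denote these real coordinates. The equation becomes
$$\dot\varphi_l=E_l+F^1_l(\varphi,y),\qquad\dot y_l=F^2_l(\varphi,y),\qquad F^1_l+iF^2_l=\sum_\nu a_\nu e^{m_\nu\cdot y+ik_\nu\cdot\varphi}.\tag{3.4}$$
The sum is over tuples $\nu=(l,j)$ and $\nu=(l,j_1,j_2,j_3)$. With $\delta_j$ the unit vectors, these have respectively
$$a_\nu=\frac{|q_j|}{|q_l|}\langle\phi_l,(f-W)\phi_j\rangle,\qquad k_\nu=\delta_l-\delta_j,\qquad m_\nu=\delta_j-\delta_l,$$
and
$$a_\nu=\beta\frac{|q_{j_1}q_{j_2}q_{j_3}|}{|q_l|}\sum_x(\phi_l\phi_{j_1}\phi_{j_2}\phi_{j_3})(x),\quad k_\nu=\delta_l-\delta_{j_1}+\delta_{j_2}-\delta_{j_3},\quad m_\nu=\delta_{j_1}+\delta_{j_2}+\delta_{j_3}-\delta_l.$$
All $a_\nu$ are real, so $F^1$ is even and $F^2$ is odd in $\varphi$.

Let $\lambda_\nu^+$ and $\lambda_\nu^-$ be the largest and smallest $\lambda_j$ over the entries of $\nu$. Then
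$$|a_\nu|_{\mathcal B}\le e^{-1.7\lambda^+_\nu-(\lambda^+_\nu-\lambda^-_\nu)}.\tag{3.5}$$
To see this, apply (2.3) to the two extreme entries and put $\omega_\nu=\lambda_\nu^+-\lambda_\nu^-$. For a pair, the matrix element has norm at most $2e^{-(7/4-2\kappa)\lambda_\nu^+-18\omega_\nu}$ by (3.3), and the ratio has norm at most $Ce^{0.02\lambda^+_\nu+\omega_\nu}$. For a quadruple, the sum is at most $e^{2\kappa\lambda^+_\nu-20\omega_\nu}$, and the ratio has norm at most $Ce^{-1.96\lambda^+_\nu+3\omega_\nu}$.

We look for solutions $\varphi=\theta+h^1(\theta)$, $y=h^2(\theta)$, where $\theta$ moves linearly and
$$h^i_j(\theta)=\sum_kh^i_{j,k}e^{ik\cdot\theta}$$
is real valued, with coefficients depending on $q$. Write $F(h)(\theta)=F(\theta+h^1(\theta),h^2(\theta))$, and let $\langle\cdot\rangle$ be the zeroth Fourier coefficient. The frequency associated with $h$ is
$$\hat\omega=E+\langle F^1(h)\rangle.$$

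**Lemma 3.2 (Twist).** *Suppose that $\sum_k|h^i_{j,k}|_{\mathcal B}\le e^{-\lambda_j}$ for all $i,j$. Given $k\ne0$, let $j$ maximize $|k_j|e^{-9\lambda_j/4}$. If $q',q''\in\mathcal B$ differ only in the coordinate $p_j$, then*
$$|k\cdot\hat\omega(q')-k\cdot\hat\omega(q'')|\ge|k_j|e^{-9\lambda_j/4}|p'_j-p''_j|.$$

*Proof.* The quadruples with $k_\nu=0$ are $(l,l,i,i)$ and $(l,i,i,l)$, and they coincide when $i=l$. They contribute $\langle\phi_l,W\phi_l\rangle-\beta\|\phi_l\|_4^4|q_l|^2$ to $\langle F^1_l(0)\rangle$. The pair $(l,l)$ contributes $\langle\phi_l,(f-W)\phi_l\rangle$. So $W$ cancels, and
$$\hat\omega_l=E_l+\langle\phi_l,f\phi_l\rangle-\beta\|\phi_l\|_4^4|q_l|^2+\langle F^1_l(h)-F^1_l(0)\rangle.\tag{3.6}$$
Substituting $h$ multiplies the term $\nu$ by $\exp(m_\nu\cdot h^2+ik_\nu\cdot h^1)$. This differs from $1$ by at most $Ce^{-\lambda^-_\nu}$ in the norm $\sum_k|\cdot|_{\mathcal B}$. By (3.5) and (2.3), the last term of (3.6) has norm at most
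$$C\sum_{\nu=(l,\dots)}e^{-2.7\lambda^+_\nu}\le e^{-5\lambda_l/2}.$$
By the choice of $j$, these terms contribute at most
$$\sum_l|k_l|e^{-5\lambda_l/2}\le|k_j|e^{-9\lambda_j/4}$$
to the Lipschitz constant of $k\cdot\hat\omega$. On the other hand, Hölder's inequality gives $\|\phi_j\|_4^4\ge\|\phi_j\|_1^{-2}\ge e^{-2\kappa\lambda_j}$. Hence $\|\phi_j\|_4^4|q_j|^2$ increases in $p_j$ at rate at least $2e^{-9\lambda_j/4}$. $\square$

## IV. The iteration

The scales are
$$\ell_n=(1.1)^n\,s\lambda_*/5,\qquad\varepsilon_n=e^{-\ell_n},\qquad\rho_n=\varepsilon_n^{100},\qquad r_n=\rho_n/\ell_n^3.$$
We use Fourier weights $w_n(k)=\sum_jw_{n,j}|k_j|$, where
$$w_{0,j}=\frac{s\lambda_j}{20},\qquad w_{n+1,j}=w_{n,j}-\frac1{\ell_n}-\min\Big(2\ell_n,\frac{\lambda_j}B\Big)\mathbf 1_{\{\lambda_j>\ell_n\}}.\tag{4.1}$$
Splitting the sum over $n$ at $\ell_n=\lambda_j/B$ shows that the total decrease is at most $11/\ell_0+(23+11\log B)\lambda_j/B$. Hence $w_{n,j}\ge w_{0,j}/2\ge1$ for all $n$.

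Let $U$ be a vector, a matrix, or a block of these, whose entries are Fourier series in $\theta$. Let $l$ be the row index. We set
$$\|U\|_{n,q}=\sum_{\text{entries}}\ \sum_k\big(e^{\lambda_l}|U_k|_{\mathcal B(q,r_n)}\big)^s\,e^{w_n(k)}.\tag{4.2}$$
We say that $\|U\|_n\le M$ *on* $\Pi$ if $U$ is defined on $\mathcal B(q,r_n)$ and $\|U\|_{n,q}\le M$ for every $q\in\Pi$.

The expression (4.2) is subadditive, submultiplicative, complete, and decreasing in $n$. In particular, Neumann series can be used as in a Banach algebra. Note that $\|U\|_n\le M$ bounds the sum of the norms $|U_k|_{\mathcal B}$ in row $l$ by $e^{-\lambda_l}M^{1/s}$.

Write $\partial h=(\partial h_l/\partial\theta_j)_{l,j}$ and $D_\omega=\omega\cdot\partial_\theta$. By (4.1), for vectors $\delta$ independent of $\theta$,
$$\|\partial h\|_{n+1}\le\ell_n\|h\|_n,\qquad\|D_\delta U\|_{n+1}\le\ell_n\|\delta\|_n\|U\|_n.\tag{4.3}$$

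By (3.5), (2.3) and $w_0(k_\nu)\le s\lambda_\nu^+/5$, the sum over all tuples satisfies
$$\sum_\nu(e^{\lambda_l}|a_\nu|_{\mathcal B})^se^{w_0(k_\nu)}\le\sum_\nu e^{-s\lambda^+_\nu/2}\le2e^{-s\lambda_*/4}.$$
Let $F'(h)$ be the Jacobian of $F$ in $(\varphi,y)$, evaluated at $(\theta+h^1,h^2)$. Expanding the exponentials in (3.4) gives, for $\|h\|_n,\|\tilde h\|_n\le1$,
$$\begin{gathered}\|F(h)\|_n+\|F'(h)\|_n\le\varepsilon_0,\qquad\|F'(\tilde h)-F'(h)\|_n\le\|\tilde h-h\|_n,\\\|F(\tilde h)-F(h)-F'(h)(\tilde h-h)\|_n\le\|\tilde h-h\|_n^2.\end{gathered}\tag{4.4}$$

The equation for an invariant torus with real frequency $\omega=\omega(q)$ is $\mathcal E=0$, where
$$\mathcal E=D_\omega h+(\omega-E,0)-F(h).$$
We replace the inverse of $D_\omega$ by the Fourier multiplier
$$\Gamma_n:\qquad-i\,\mathbf 1_{\{|k|\le\ell_n^3\}}\,\frac{k\cdot\omega}{\max\big((k\cdot\omega)^2,\rho_{n+1}^2\big)}.$$
It preserves real valued series and exchanges even and odd ones. The next lemma replaces the Diophantine condition.

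**Lemma 4.1.** *Suppose that on $\Pi\subset\Pi_0$*
$$\|h\|_n\le1,\qquad\|\omega-E\|_n\le1,\qquad\|\mathcal E\|_n\le\varepsilon_n^{1/2}.$$
*Let $\langle U\rangle=0$ and $\|U\|_n\le M$ on $\Pi$. Then there is $\Pi'\subset\Pi$ with $\mathbb P(\Pi\setminus\Pi')\le\varepsilon_n$ on which*
$$\|\Gamma_nU\|_{n+1}\le\varepsilon_n^{-1/100}M,\qquad\|U-D_\omega\Gamma_nU\|_{n+1}\le\varepsilon_nM.$$

*Proof.* Put $\rho=\rho_{n+1}=\varepsilon_n^{110}$. The function $k\cdot\omega$ has Lipschitz constant at most $|k|$. So the multipliers of $\Gamma_n$ and $1-D_\omega\Gamma_n$ have $|\cdot|_{\mathcal B}$-norm at most $3\ell_n^3\rho^{-2}$. The $s$-th power of this number is less than $\varepsilon_n^{-1/100}$, which proves the first bound.

For the second bound we divide the $k\ne0$ into four classes. Call $k$ *far* if $\lambda_j>\ell_n$ whenever $k_j\ne0$.

(a) $|k|>\ell_n^3$.

(b) $k$ is far and $\sum|k_j|\lambda_j>2B\ell_n$.

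In these two classes (4.1) gives $w_n(k)-w_{n+1}(k)\ge2\ell_n$. Together they contribute at most $\varepsilon_n^{1.99}M$.

(c) $k$ is far and $\sum|k_j|\lambda_j\le2B\ell_n$. Then $|k|\le2B$, and (2.4) gives
$$|k\cdot\omega|\ge e^{-\ell_n/2}-2Be^{-\ell_n}>\rho$$
on the whole ball. The multiplier of $1-D_\omega\Gamma_n$ vanishes.

(d) $k$ is not far and $|k|\le\ell_n^3$. Let
$$\mathcal R_k=\{q\in\Pi:|k\cdot\omega(q)|<2\rho\}.$$
For $q\in\Pi\setminus\mathcal R_k$, the multiplier vanishes on $\mathcal B(q,r_{n+1})$. Let $M_k(q,r)$ be the contribution of $k$ to (4.2), with weight $w_n$ and ball $\mathcal B(q,r)$. Class (d) contributes at most $\varepsilon_n^{-1/100}X(q)$, where
$$X(q)=\sum_{k\text{ in (d)}}\mathbf 1_{\mathcal R_k}(q)\,M_k(q,r_{n+1}).$$
Let $\Pi^+=\bigcup_{q\in\Pi}\mathcal B(q,r_n/2)$. On $\Pi^+$ we have $\sum_kM_k(q,r_n/2)\le M$. We claim that for each $k$ in (d),
$$\mathbb E\big[\mathbf 1_{\mathcal R_k}M_k(q,r_{n+1})\big]\le\varepsilon_n^7\,\mathbb E\big[\mathbf 1_{\Pi^+}M_k(q,r_n/2)\big].\tag{4.5}$$
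Summing (4.5) over $k$ gives $\mathbb EX\le\varepsilon_n^7M$. By Markov's inequality, we can then take $\Pi'=\Pi\cap\{X\le\varepsilon_n^2M\}$.

To prove (4.5), choose $j$ as in Lemma 3.2. Since $k$ is not far, $|k_j|e^{-9\lambda_j/4}\ge\varepsilon_n^{9/4}$. In particular $\lambda_j\le2\ell_n$. Condition on $\xi^{(j)}$ and $\vartheta_j$, so that only $p_j$ varies. Divide the $p_j$-axis into intervals of length $r_n/4$, and consider an interval $I$ that meets $\Pi$. Then $I\subset\Pi^+$, and we have three facts.

- We have $\omega-\hat\omega=\langle\mathcal E^1\rangle$, whose entries are at most $\varepsilon_n^{1/(2s)}$. So $|k\cdot\hat\omega|<3\rho$ on $\mathcal R_k$. By Lemma 3.2, $\operatorname{mes}(I\cap\mathcal R_k)\le6\rho\,\varepsilon_n^{-9/4}$.
- By (3.1), the conditional density of $p_j$ is proportional to $e^{2p_j-|Z_j|^2}$. On $I$ we have $|\partial Z_j/\partial p_j|=|q_j|\varsigma_j\le e^{\lambda_j}$ and $|Z_j|\le2e^{\lambda_j}$. The logarithmic derivative of the density is at most $6\varepsilon_n^{-4}$, so the density varies on $I$ by a factor at most $2$.
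- For $q,q'\in I$ we have $\mathcal B(q,r_{n+1})\subset\mathcal B(q',r_n/2)$. Hence $M_k(q,r_{n+1})\le M_k(q',r_n/2)$.

It follows that the contribution of $I$ to the left side of (4.5) is at most $48\rho\,\varepsilon_n^{-9/4}/r_n$ times its contribution to the expectation on the right. This factor equals $48\ell_n^3\varepsilon_n^{31/4}\le\varepsilon_n^7$. $\square$

*Remark.* All functions in the iteration are given by explicit series, and suprema over balls can be restricted to rational displacements. The sets $\Pi$ that occur are therefore Borel. The sets $\Pi^+$ are analytic, hence measurable.

**Proposition 4.2.** *Outside a set of $q$ of probability $Ce^{-s\lambda_*/5}$, the solution of (2.1) with potential $V'$ is almost periodic in $\ell^2$, and*
$$|\langle\phi_l,u(t)\rangle|\le2|q_l|\quad\text{for all }l\text{ and }t.\tag{4.6}$$

*Proof.* We construct four real valued objects: a pair $h$ with $h^1$ odd and $h^2$ even, a frequency $\omega$, an initial phase $\theta_*$, and an even matrix $N(\theta)$. Besides $\mathcal E$, there are two further errors:
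$$\mathcal M=(\theta_*-\vartheta,0)+h(\theta_*),\qquad R=N^{-1}\big(D_\omega N-\mathcal A(h)N\big).$$
Here
$$\mathcal A(h)=F^2_y-\partial h^2\,(1+\partial h^1)^{-1}F^1_y,$$
and $F^i_y$ are blocks of $F'(h)$. The equation $\mathcal M=0$ is the initial condition. The equation $R=0$ makes the linearized equation triangular. The series $\mathcal E^1$ is even, while $\mathcal E^2$ and $R$ are odd.

For $n=0,4,8,\dots$ we construct decreasing sets $\Pi_n$ on which
$$\|h\|_n,\ \|\partial h\|_n,\ \|N-1\|_n,\ \|\omega-E\|_n,\ \|\theta_*-\vartheta\|_n\ \le\ \sum_{i<n}\varepsilon_i^{0.9}\le\tfrac12,\tag{4.7}$$
$$\|\mathcal E\|_n,\ \|\mathcal M\|_n,\ \|R\|_n\ \le\ \varepsilon_n.\tag{4.8}$$
For $n=0$ take $h=0$, $\omega=E$, $\theta_*=\vartheta$, $N=1$, and use (4.4).

Assume (4.7) and (4.8), and put $\varepsilon=\varepsilon_n$. Since $|e^{ik\cdot\theta_*}|_{\mathcal B}\le1+|k|$ and $w_n(k)\ge|k|$, evaluation at $\theta_*$ does not increase norms. Define
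$$\Phi=\begin{pmatrix}1+\partial h^1&0\\\partial h^2&N\end{pmatrix},\qquad S=-(1+\partial h^1)^{-1}F^1_yN.$$
The matrix $S$ is even, and $\|S\|_n+\|\Phi^{\pm1}-1\|_n\le C$. The operator $D_\omega-F'(h)$ maps the first column of $\Phi$ to $\partial\mathcal E$, as one sees by differentiating $\mathcal E$. It maps the second column to $\Phi\binom SR$, by the definitions of $S$ and $R$. Thus for any pair $z$,
$$(D_\omega-F'(h))(\Phi z)=\Phi\begin{pmatrix}D_\omega z^1+Sz^2\\D_\omega z^2+Rz^2\end{pmatrix}+(\partial\mathcal E)z^1.\tag{4.9}$$

*Correction of $h$, $\omega$ and $\theta_*$.* Put $Y=\Phi^{-1}\mathcal E$ and $Y_*=\Phi(\theta_*)^{-1}\mathcal M$. Both have norm at most $C\varepsilon$. The series $Y^1$ is even. The series $Y^2$ is odd, so it has zero mean. Define in turn
$$\begin{aligned}z^2&=-\Gamma_nY^2+(\Gamma_nY^2)(\theta_*)-Y_*^2,&\qquad\delta\omega&=-\langle Y^1+Sz^2\rangle,\\z^1&=-\Gamma_{n+1}(Y^1+Sz^2+\delta\omega),&\delta\theta&=-Y_*^1-z^1(\theta_*).\end{aligned}$$
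Then $z^2$ is even and $z^1$ is odd. So $h_+=h+\Phi z$ has the required parity. Let $\omega_+=\omega+\delta\omega$ and $\theta_{*+}=\theta_*+\delta\theta$.

Apply Lemma 4.1 at levels $n$ and $n+1$, and then (4.3). After removing probability at most $2\varepsilon$, we have
$$\|z\|_{n+3},\ \|\Phi z\|_{n+3},\ \|\partial(\Phi z)\|_{n+3},\ \|\delta\omega\|_{n+3},\ \|\delta\theta\|_{n+3},\ \|\partial\mathcal E\|_{n+3}\ \le\ \varepsilon^{0.97}.\tag{4.10}$$
Since $D_{\delta\omega}h+(\delta\omega,0)=\Phi\binom{\delta\omega}0$, (4.9) gives
$$\begin{aligned}\mathcal E_+={}&\Phi\begin{pmatrix}(1-D_\omega\Gamma_{n+1})(Y^1+Sz^2+\delta\omega)\\(1-D_\omega\Gamma_n)Y^2+Rz^2\end{pmatrix}+(\partial\mathcal E)z^1+\partial(\Phi z)\,\delta\omega\\&-\big[F(h_+)-F(h)-F'(h)\Phi z\big].\end{aligned}$$
By Lemma 4.1, (4.4) and (4.10), $\|\mathcal E_+\|_{n+3}\le C\varepsilon^{1.94}$.

By construction, $\mathcal M+\Phi(\theta_*)\big((\delta\theta,0)+z(\theta_*)\big)=0$. Therefore
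$$\mathcal M_+=\big[h(\theta_{*+})-h(\theta_*)-\partial h(\theta_*)\delta\theta\big]+\big[(\Phi z)(\theta_{*+})-(\Phi z)(\theta_*)\big].$$
Apply Taylor's formula to each $e^{ik\cdot\delta\theta}$. The resulting powers of $|k|$ are absorbed by the Fourier weight, and $\|\mathcal M_+\|_{n+3}\le C\varepsilon^{1.94}$.

*Correction of $N$.* The matrix
$$\tilde R=N^{-1}\big(D_{\omega_+}N-\mathcal A(h_+)N\big)=R+N^{-1}\big(D_{\delta\omega}N-(\mathcal A(h_+)-\mathcal A(h))N\big)$$
is odd. By (4.3), (4.4) and (4.10), $\|\tilde R\|_{n+3}\le\varepsilon^{0.96}$. Apply Lemma 4.1 at level $n+3$, now with $(h_+,\omega_+)$, and put
$$T=-\Gamma_{n+3}\tilde R,\qquad N_+=N(1+T).$$
Then $T$ is even, $\|T\|_{n+4}\le\varepsilon^{0.94}$, and
$$R_+=(1+T)^{-1}\big((1-D_{\omega_+}\Gamma_{n+3})\tilde R+\tilde RT\big),\qquad\|R_+\|_{n+4}\le C\varepsilon^{1.9}.$$
Since $\varepsilon_{n+4}=\varepsilon^{1.4641}$, (4.7) and (4.8) hold at level $n+4$, on a set $\Pi_{n+4}$ with $\mathbb P(\Pi_n\setminus\Pi_{n+4})\le3\varepsilon_n$.

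*The limit.* By (3.2), the complement of $\bigcap\Pi_n$ has probability at most $C\varepsilon_0$. Let $q\in\bigcap\Pi_n$. Recall that $w_n(k)\ge|k|$. By (4.10), $\omega$ and $\theta_*$ converge uniformly, and $h$ converges in the norm $\sup_{i,l}e^{\lambda_l}\sum_k(1+|k|)|h^i_{l,k}|$. The limits satisfy $\mathcal E=0$, $\mathcal M=0$ and $|h^i_l|\le e^{-\lambda_l}$. With $\theta(t)=\theta_*+\omega t$, the functions
$$c_l(t)=|q_l|\exp\big(h^2_l(\theta(t))-i\theta_l(t)-ih^1_l(\theta(t))\big)$$
therefore solve (3.4), and $c_l(0)=q_l$. Each $c_l$ is almost periodic and satisfies (4.6). Since $\sum|q_l|<\infty$, the series $\sum c_l(t)\phi_l$ converges in $\ell^2$ uniformly in $t$. Its sum is almost periodic, and by uniqueness it is the solution. $\square$

## V. Proof of Theorem 1.1 and Corollary 1.2

*Proof of Theorem 1.1.* Let $u'$ be the solution of (2.1) with potential $V'$ and initial state $u_0$. Let $\mathcal G'$ be the event that $u'$ is almost periodic and
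$$\sup_t|u'(t,x)|\le2\sum_yQ(x,y)|u_0(y)|\quad\text{for all }x,\tag{5.1}$$
where $Q$ is formed from $V$. The bound (4.6) implies (5.1). By Propositions 2.1 and 4.2 and Lemma 3.1, there is $\delta\le Ce^{-c\lambda_*}$, with $c=c(d)$, that bounds both the probability of the complement of $\mathcal G'$ and the total variation distance in Lemma 3.1.

We have $Q\le1$, and $Q$ is independent of $u_0$. So Minkowski's inequality, (H2) and (2.2) give
$$\mathbb E\Big[\mathbf 1_{\mathcal G'}\sup_t|u'(t,x)|^2\Big]\le C\Big(\sum_ye^{-\mu|x-y|/2}e^{-\lambda(y)}\Big)^2\le Ce^{-2\lambda(x)}.\tag{5.2}$$

It remains to return from $V'$ to $V$. Let $\mathsf P$ be the law of $(V,u_0)$. Let $\mathsf P'$ be the image under $(V',u_0)$ of the probability measure restricted to $\mathcal G'$. The largest measure lying below both $\mathsf P$ and $\mathsf P'$ has mass at least $1-2\delta$. Write it as $\chi\mathsf P$ with $0\le\chi\le1$, and put $\mathcal G=\{\chi\ge1/2\}$. Then
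$$\mathsf P(\mathcal G)\ge1-4\delta,\qquad\mathbf 1_{\mathcal G}\,\mathsf P\le2\mathsf P'.$$
The solution is a measurable function of the potential and the initial state. Hence it is almost periodic on $\mathcal G$, after removing a null set, and (5.2) gives (1.3). Undoing the rescaling of sect. II proves the theorem. $\square$

*Proof of Corollary 1.2.* Rescale as in sect. II. The resulting $\lambda$ need not be large, but $\lambda(x)\ge(A+1)\log(2+|x|)-C'$, with $C'$ depending on $\beta/\gamma$. For large $n$, the functions
$$\lambda^{(n)}=\max(\lambda,n),\qquad\psi^{(n)}=\psi\,\mathbf 1_{\{\lambda\ge n\}}$$
satisfy (2.2) with $\lambda_*=n$. They differ from $\lambda,\psi$ at only finitely many sites. So the corresponding Gaussian measure is equivalent to the original one, and condition (1.4) is unchanged.

Let $\mathcal Z$ be the set of $V$ for which the initial states described in the corollary form a null set. By the equivalence, $\mathcal Z$ does not depend on $n$. By what we have just proved, the solution is almost periodic and satisfies (1.4) with joint probability at least $1-Ce^{-cn}$. Fubini's theorem gives $\mathbb P(\mathcal Z)\le Ce^{-cn}$. Let $n\to\infty$. $\square$

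## References

[Ai] M. Aizenman, *Localization at weak disorder: some elementary bounds*, Rev. Math. Phys. 6 (1994).

[AM] M. Aizenman, S. Molchanov, *Localization at large disorder and at extreme energies: an elementary derivation*, Commun. Math. Phys. 157 (1993).

[AW] M. Aizenman, S. Warzel, *Random Operators*, AMS, 2015.

[An] P. W. Anderson, *Absence of diffusion in certain random lattices*, Phys. Rev. 109 (1958).

[BP] J. Bernier, M. Procesi, *Lagrangian invariant tori for completely resonant nonlinear Schrödinger equations*, arXiv:2610.26044.

[BCGP] L. Biasco, L. Corsi, G. Gentile, M. Procesi, *Asymptotically full measure sets of almost-periodic solutions for the NLS equation*, arXiv:2412.02648.

[Bo] J. Bourgain, *On invariant tori of full dimension for 1D periodic NLS*, J. Funct. Anal. 229 (2005).

[BW1] J. Bourgain, W.-M. Wang, *Anderson localization for time quasi-periodic random Schrödinger and wave equations*, Commun. Math. Phys. 248 (2004).

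[BW2] J. Bourgain, W.-M. Wang, *Quasi-periodic solutions of nonlinear random Schrödinger equations*, J. Eur. Math. Soc. 10 (2008).

[BG] Yu. Brudnyi, M. Ganzburg, *On an extremal problem for polynomials in n variables*, Math. USSR Izv. 7 (1973).

[CSW] H. Cong, Y. Shi, X. Wu, *Long-time Anderson localization for the nonlinear random Schrödinger equation on $\mathbb Z^d$*, 2024.

[CSZ] H. Cong, Y. Shi, Z. Zhang, *Long-time Anderson localization for the nonlinear Schrödinger equation revisited*, arXiv:2006.04332.

[DHP] W. De Roeck, F. Huveneers, O. Prośniak, *Long persistence of localization in a disordered anharmonic chain beyond the atomic limit*, arXiv:2308.11243.

[FKS1] S. Fishman, Y. Krivolapov, A. Soffer, *On the distribution of linear combinations of eigenvalues of the Anderson model*, arXiv:0809.0121.

[FKS2] S. Fishman, Y. Krivolapov, A. Soffer, *The nonlinear Schrödinger equation with a random potential: results and puzzles*, arXiv:1108.2956.

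[FlKS] S. Flach, D. Krimer, Ch. Skokos, *Universal spreading of wave packets in disordered nonlinear systems*, Phys. Rev. Lett. 102 (2009).

[FS] J. Fröhlich, T. Spencer, *Absence of diffusion in the Anderson tight binding model for large disorder or low energy*, Commun. Math. Phys. 88 (1983).

[FSW] J. Fröhlich, T. Spencer, C. E. Wayne, *Localization in disordered, nonlinear dynamical systems*, J. Stat. Phys. 42 (1986).

[Im] J. Imbrie, *Localization and eigenvalue statistics for the lattice Schrödinger operator with discrete disorder*, Rev. Math. Phys. 33 (2021).

[JKA] M. Johansson, G. Kopidakis, S. Aubry, *KAM tori in 1D random discrete nonlinear Schrödinger model?*, arXiv:1007.1912.

[KS] H. Kunz, B. Souillard, *Sur le spectre des opérateurs aux différences finies aléatoires*, Commun. Math. Phys. 78 (1980).

[LW] W. Liu, W.-M. Wang, *Nonlinear Anderson localized states at arbitrary disorder*, arXiv:2201.00173.

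[LGJV] R. de la Llave, A. González, À. Jorba, J. Villanueva, *KAM theory without action-angle variables*, Nonlinearity 18 (2005).

[MSWZ] L. Mi, Y. Sun, P. Wang, J. Zhao, *Super power-law long time dynamical localization for nonlinear disordered Schrödinger equation*, arXiv:2612.26818.

[Mi] N. Minami, *Local fluctuation of the spectrum of a multidimensional Anderson tight binding model*, Commun. Math. Phys. 177 (1996).

[Mo] J. Moser, *Convergent series expansions for quasi-periodic motions*, Math. Ann. 169 (1967).

[PS] A. Pikovsky, D. Shepelyansky, *Destruction of Anderson localization by a weak nonlinearity*, Phys. Rev. Lett. 100 (2008).

[Pö] J. Pöschel, *Small divisors with spatial structure in infinite dimensional Hamiltonian systems*, Commun. Math. Phys. 127 (1990).

[Si] B. Simon, *Cyclic vectors in the Anderson model*, Rev. Math. Phys. 6 (1994).

[SW] A. Soffer, W.-M. Wang, *Anderson localization for time periodic random Schrödinger operators*, Comm. Partial Differential Equations 28 (2003).

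[TL] Z. Tong, Y. Li, *What is the fate of full-dimensional tori with polynomial decay in nonlinear Schrödinger equations?*, arXiv:2610.22072.

[WZ] W.-M. Wang, Z. Zhang, *Long time Anderson localization for nonlinear random Schrödinger equation*, arXiv:0805.3520.
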